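\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fz}{\mathfrak{z}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{\Large\bf Extending the open-dense orbit\\ of a connection with invariant volume}
\author{Claude}
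\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}
Let a group act with a dense orbit on a connected manifold, preserving a smooth connection and a finite volume. By a theorem of Gromov, the connection is locally homogeneous on a dense open set, and this set is expected to be the whole manifold. We prove this in every dimension when the dense orbits fill a set of positive volume and the unipotent radical of the isotropy is normalized by a Cartan subalgebra of the Killing algebra. This covers all ergodic actions with completely reducible derivative. We also prove it, with no dynamical hypothesis, whenever the geometry of the dense open set is that of some closed locally homogeneous manifold. The question remains open in full generality.

\section{Introduction}

A rigid geometric structure cannot have a topologically transitive group of automorphisms without having many local symmetries. This is the content of Gromov's open-dense orbit theorem \cite{Gr,DG}: if the structure is of algebraic type and its automorphism group has a dense orbit, then it is \emph{locally homogeneous} on a dense open set, in the sense that any two points of that set are related by a local automorphism.

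To classify such actions, one needs local homogeneity on the whole manifold. The passage from the dense open set to the whole manifold is expected to be always possible for closed manifolds with an invariant volume; see the discussion of \cite[Question 1.2]{Fr}. It has been carried out in few situations. Benoist, Foulon and Labourie did it for contact Anosov flows with smooth splitting \cite{BFL}. For Lorentz metrics in dimension $3$, it was done by Dumitrescu \cite{Du} and by Dumitrescu and Melnick \cite{DM} in the analytic category, and by Frances \cite{Fr} in the smooth category. For ergodic analytic actions of higher-rank lattices, Rodriguez Hertz and Wang \cite{RW} recently obtained a homogeneous model on a dense open set of full volume. The results below put no restriction on the dimension, the signature or the abstract structure of the group, and they do not require analyticity.

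Everything is of class $C^\infty$. By a \emph{unimodular structure} $\phi$ on a manifold $M$ we mean a torsion-free connection $\nabla$, a positive density $\mu$, not necessarily parallel, and a finite family of tensor fields. A pseudo-Riemannian metric is an example. So is an arbitrary connection together with a density, the torsion being listed among the tensors.

Let $A$ be a group of automorphisms of $\phi$ with a dense orbit. A \emph{refinement} of $\phi$ is obtained by restricting $\phi$ to a dense $A$-invariant open set and adding finitely many $A$-invariant tensor fields defined there. Each refinement, $\phi$ included, is locally homogeneous on a dense open set. On that set it has a Lie algebra $\g$ of germs of Killing fields and a real algebraic isotropy group $H\subset \GL(n,\RR)$, where $n=\dim M$. We write $\h\subset\g$ for the Lie algebra of $H$, and $\n$ for that of its unipotent radical. Recall that a Cartan subalgebra is a nilpotent subalgebra equal to its own normalizer.

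\begin{theorem}\label{main}
Let $\phi$ be a unimodular structure of finite volume on a connected manifold $M$. Let $A$ be a group of automorphisms of $\phi$ such that the points with dense $A$-orbit form a set of positive volume. Suppose that, for some refinement of $\phi$, the subalgebra $\n$ is normalized by a Cartan subalgebra of $\g$. Then $\phi$ is locally homogeneous on all of $M$.
\end{theorem}

The hypothesis on the orbits holds for every ergodic action. The hypothesis on $\n$ holds in two situations that can be recognized on the action itself. For the first, say that the derivative of $A$ is \emph{completely reducible} if every smooth invariant subbundle of $TM$, defined over a dense invariant open set, has a smooth invariant complement over a possibly smaller such set.

\begin{corollary}\label{reducible}
Let $A$ act ergodically on a connected manifold, preserving a unimodular structure $\phi$ of finite volume. If the derivative of $A$ is completely reducible, then $\phi$ is locally homogeneous.
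\end{corollary}

In the second situation a single dense orbit is enough.

\begin{corollary}\label{hyperbolic}
Let $\phi$ be a unimodular structure on a closed connected manifold, and let $A$ be a group of automorphisms with a dense orbit. Suppose that $A$ preserves $k\geq0$ vector fields that are linearly independent at some point, and that some element of $A$ has exactly $k$ zero Lyapunov exponents at almost every point. Then $\phi$ is locally homogeneous.
\end{corollary}

This applies to topologically transitive, non-uniformly hyperbolic diffeomorphisms ($k=0$) and flows ($k=1$).

The volume must be finite in Theorem \ref{main}. Indeed, equip $\RR^2$ with its flat connection, its area and the vector field $x\,\partial_x$. The automorphisms $(x,y)\mapsto(ax,a^{-1}y+b)$, $a\neq0$, are transitive on $\{x\neq0\}$, where the isotropy is finite, but the vector field vanishes on $\{x=0\}$. For connections without an invariant volume, Dumitrescu and Guillot \cite{DuG} found analytic examples on tori that are locally homogeneous only on a proper dense open set.

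Our second theorem has no hypothesis on the isotropy and involves no group action.

\begin{theorem}\label{models}
Let $\phi_0$ be a locally homogeneous unimodular structure on a closed manifold $M_0$. Let $\phi$ be a unimodular structure on a connected manifold $M$. If $\phi$ is locally isomorphic to $\phi_0$ at the points of a dense subset of $M$, then it is locally isomorphic to $\phi_0$ at every point.
\end{theorem}

Thus no surgery on a closed locally homogeneous manifold can produce a non-homogeneous structure while retaining the original one on a dense set. This is close in spirit to the theorem of Benveniste and Fisher \cite{BF} that the blown-up lattice actions of Katok and Lewis preserve no rigid structure.

These results do not settle the general question, even for ergodic actions. They show that an ergodic counterexample would need a non-reductive isotropy group, with $\n$ normalized by no Cartan subalgebra, for every refinement. Its local geometry would moreover have no closed locally homogeneous model.

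Both theorems rest on one criterion. Evaluating the volume on $n$ Killing fields gives an element $\xi\in\Lambda^n\g^*$. We show that local homogeneity can fail at a boundary point only if $0$ lies in the closure of the orbit of $\xi$ under inner automorphisms. When $\h=0$ and $\g$ is unimodular, $\xi$ is invariant, and this is the determinant argument of \cite{Du}. That paper also uses the closedness of unipotent orbits and the divergence of an invariant vector field, both of which reappear below. Frances \cite[\S3.1]{Fr} has a different criterion, which requires the orbit of the curvature jet to be closed. Our use of Lie algebra cohomology, and of the trace of the normalizer of the isotropy, follows the obstructions to compact models found by Benoist and Labourie \cite{BL} and by Morita \cite{Mo}. For flat connections, the earlier work of Goldman and Hirsch \cite{GH} exploits the class of the volume in a related way.

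For metrics, Theorem \ref{main} gives the following alternative.

\begin{corollary}\label{metrics}
Let $(M,g)$ be a connected pseudo-Riemannian manifold of finite volume, and let $A$ be an ergodic group of isometries. Either $g$ is locally homogeneous, or $A$ preserves a non-zero smooth totally isotropic subbundle of $TM$ over a dense open set.
\end{corollary}

To see this, apply Theorem \ref{main} if $\n=0$. Otherwise let $E\subset\RR^n$ be the space of vectors annihilated by $\n$. Since $\n$ consists of skew-adjoint maps, $E^\perp=\n\cdot\RR^n$. This subspace is non-zero and $\n$-invariant, so it meets $E$ non-trivially by Engel's theorem. Hence $E\cap E^\perp$ is a non-zero, $H$-invariant, totally isotropic subspace, and it defines the required subbundle.

\section{Orbits of local automorphisms}

We first recall Singer's description of local homogeneity \cite{Si}, in the form that we need; see also \cite{Gr,DG}.

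Let $F\to M$ be the frame bundle. The solder form and the connection form together give a coframe
$$\omega:TF\longrightarrow \RR^n\oplus\mathfrak{gl}(n,\RR).$$
Let $\Phi_r:F\to W_r$ record the components of the curvature $R$, of the tensor $\mu^2$, of the other tensors of $\phi$, and of their covariant derivatives up to order $r$. This map is equivariant for an algebraic representation of $\GL(n,\RR)$ on $W_r$. In the coframe $\omega$, the coefficients of $d\omega$ are determined by $\Phi_0$, and those of $d\Phi_r$ are determined by $\Phi_{r+1}$.

Fix a point $x\in M$ and a frame $q$ at $x$. Put $w_r=\Phi_r(q)$, and let $O_r$ be its orbit. The stabilizers of the $w_r$ form a decreasing sequence of real algebraic groups. We fix $r$ such that $w_r$ and $w_{r+1}$ have the same stabilizer $H$.

\begin{lemma}\label{singer}
Suppose that the germ of $\phi$ at $x$ occurs, up to isomorphism, at a dense set of points. Let $U$ be the set of points over which $\Phi_{r+1}$ takes its values in $O_{r+1}$.

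(i) The set $U$ is open and dense, and it is exactly the set of points at which this germ occurs.

(ii) The set $Q=\Phi_{r+1}^{-1}(w_{r+1})$ is a principal $H$-bundle over $U$. The form $\omega$ restricts to a coframe of $Q$ with values in a fixed vector space $\g$, and $d\omega+\frac12[\omega,\omega]=0$ for a Lie bracket on $\g$.
\end{lemma}

\begin{proof}
The set $U$ contains every point at which the germ occurs. Hence it is dense, and $\Phi_{r+1}(F)\subset\overline{O_{r+1}}$. An orbit of a real algebraic representation is open in its closure, so $U$ is open.

By equivariance, $Q$ is a principal $H$-bundle over $U$. By the choice of $r$, it is also the level set $\Phi_r^{-1}(w_r)$ of the submersion $\Phi_r:F|_U\to O_r$. Thus $TQ=\ker d\Phi_r$. As $\Phi_{r+1}$ is constant on $Q$, the space $\g=\omega(TQ)$ and the coefficients of $d\omega$ are constant on $Q$. This proves (ii).

It follows that $Q$ is locally a Lie group with Maurer--Cartan form $\omega$. Any two of its points are therefore related by a local diffeomorphism preserving $\omega$. Such a map preserves the solder form, so it is induced by a local diffeomorphism of $U$. The latter preserves the connection form and $\Phi_0$, so it is an automorphism of $\phi$. This proves (i).
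\end{proof}

The last argument identifies $H$ with the isotropy group, and $\g$ with the algebra of germs of Killing fields at $x$. On $U$ these germs form a local system, so they can be continued along paths. The Lie algebra $\h$ is the vertical part of $\g$, and $\g/\h=\RR^n$. The group $H$ acts algebraically on $\g$ by automorphisms $\Ad(h)$, and $R_h^*\omega=\Ad(h)^{-1}\omega$. Since $H$ fixes $\mu^2$, it acts on $\g/\h$ with determinant $\pm1$. Every automorphism of $\phi$ preserves $U$, $Q$ and $\omega$. If $x$ has a dense orbit, Lemma \ref{singer} is the open-dense orbit theorem for our structures.

\subsection{Invariant theory of the volume}

Let $\fk$ be a Lie algebra of germs of Killing fields at $x$ whose values span $T_xM$. After choosing an orientation at $x$, define $\xi\in\Lambda^n\fk^*$ by
$$\xi(X_1,\dots,X_n)=\mu\big(X_1(x),\dots,X_n(x)\big).$$
We call $\xi$ the \emph{volume} of $\fk$. Let $\Int(\fk)$ be the group generated by the automorphisms $\exp(\ad X)$, $X\in\fk$. An element of $\Lambda\fk^*$ is called \emph{semistable} if the closure of its $\Int(\fk)$-orbit does not contain $0$.

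\begin{proposition}\label{extension}
Suppose that $M$ is connected and that the germ of $\phi$ at $x$ occurs at a dense set of points. If the volume of some such algebra $\fk$ is semistable, then this germ occurs at every point.
\end{proposition}

\begin{proof}
Suppose that $U\neq M$. There is then a smooth path $c:[0,1]\to M$ with $c(0)=x$, $c([0,1))\subset U$ and $c(1)\notin U$. Continue the elements of $\fk$ along $c|_{[0,1)}$. For $X\in\fk$, the values $v=X$ and $B=\nabla X$ along $c$ satisfy
$$\nabla_{\dot c}\,v=B\dot c,\qquad \nabla_{\dot c}\,B=R(\dot c,v).$$
This is a linear system whose coefficients are smooth on $[0,1]$. Hence $v$ and $B$ extend smoothly to $t=1$. Orienting $TM$ along $c$, we obtain a continuous family $\xi_t\in\Lambda^n\fk^*$, $0\le t\le1$, with $\xi_0=\xi$. The form $\xi_t$ is non-zero exactly when the evaluation map $\fk\to T_{c(t)}M$ is onto.

Consider an interval $[0,t_0)\subset[0,1)$ on which $\xi_t\neq0$. On it, choose $Z_t\in\fk$ smoothly with $Z_t(c(t))=\dot c(t)$. Killing fields preserve $\mu$, so
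$$\dot\xi_t(X_1,\dots,X_n)=\sum_i\xi_t(X_1,\dots,[Z_t,X_i],\dots,X_n).$$
It follows that $\xi_t=\xi\circ\Lambda^na_t$, where $a_t\in\Int(\fk)$ is the solution of $\dot a_t=a_t\circ\ad Z_t$ with $a_0=1$. Semistability gives $\xi_{t_0}\neq0$. Therefore $\xi_t\neq0$ on all of $[0,1]$, and $Z_t$ can be chosen smooth on this closed interval.

Let $q(t)=(e_1(t),\dots,e_n(t))$ be the frame along $c$ that starts at $q$ and solves the linear equation
$$\nabla_{\dot c}\,e_i=(\nabla Z_t)\,e_i .$$
It is defined for $0\le t\le1$. For $t<1$, the vector $\dot q(t)$ is the value at $q(t)$ of the natural lift of the Killing field $Z_t$ to $F$. Hence $\Phi_{r+1}(q(t))$ is constant. By continuity $\Phi_{r+1}(q(1))=w_{r+1}$, so $c(1)\in U$, a contradiction.
\end{proof}

To verify semistability, we first remove the reductive part of the isotropy. Write $H=L\ltimes N$, where $N$ is the unipotent radical and $L$ is a reductive algebraic subgroup. For a suitable inner product on $\RR^n$, the group $L$ is stable under transposition \cite{Mos}. Its Lie algebra splits as $\fl=\fl_1\oplus\fz$. Here $\fz$ is the $\RR$-diagonalizable part of the centre, and $\fl_1$ is the sum of $[\fl,\fl]$ and the compact part of the centre. Put $\s=\fz\oplus\n$.

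For a subspace $\h'\subset\g$, let $\xi_{\h'}\in\Lambda\g^*$ be a generator of the top exterior power of $(\g/\h')^*$. Its semistability does not depend on the choice of generator. The volume of $\g$ is $\xi_\h$.

\begin{lemma}\label{comparison}
If $\xi_\n$ or $\xi_\s$ is semistable, then so is $\xi_\h$.
\end{lemma}

\begin{proof}
Let $\h'$ be $\n$ or $\s$, and let $\rho(X)$ denote the spectral radius of $\ad X$ on $\g$. We first construct a symmetric bilinear form $b$ on $\h$, with kernel exactly $\h'$, such that
\begin{equation}\label{bound}
|b(X,X)|\le 4n\,\rho(X)^2\qquad (X\in\h).
\end{equation}
Note that the eigenvalues of $X$ on $\RR^n=\g/\h$ are among those of $\ad X$.

For $\h'=\n$, take the trace form $b_1(X,Y)=\tr(XY)$ of $\RR^n$. Its kernel contains $\n$. It is non-degenerate on $\fl$, because $\fl$ is stable under transposition.

For $\h'=\s$, let $V_j$ be the quotients of a Jordan--H\"older series of the $\h$-module $\RR^n$. On each $V_j$, the algebra $\n$ acts by zero, $\fz$ acts by real scalars, and $\fl_1$ acts with trace zero. In particular $b_1(\fl_1,\fz)=0$, so $b_1$ is non-degenerate on $\fl_1$. Let $X_j^\circ$ be the traceless part of the action of $X$ on $V_j$, and put
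$$b(X,Y)=\sum_j\tr(X_j^\circ Y_j^\circ).$$
The kernel of this form contains $\s$, and the form agrees with $b_1$ on $\fl_1$. So its kernel is $\s$. The eigenvalues of $X_j^\circ$ have modulus at most $2\rho(X)$, which gives \eqref{bound}.

Let $d=\dim\h/\h'$. Normalize $\xi_{\h'}$ so that
$$|\xi_{\h'}(X_1,\dots,X_d,Y_1,\dots,Y_n)|=|\det b(X_i,X_j)|^{1/2}\,|\xi_\h(Y_1,\dots,Y_n)|$$
for $X_i\in\h$ and $Y_j\in\g$. Fix a Euclidean norm on $\g$, and let $a$ be an automorphism of $\g$. Evaluating on an orthonormal basis adapted to $a\h'\subset a\h\subset\g$, we get
$$\|a\cdot\xi_{\h'}\|=\big|\det b(a^{-1}e_i,a^{-1}e_j)\big|^{1/2}\,\|a\cdot\xi_\h\|,$$
where $e_1,\dots,e_d$ is an orthonormal basis of the orthogonal complement of $a\h'$ in $a\h$. Now $\rho(a^{-1}X)=\rho(X)$, and $\rho$ is bounded on the unit ball. By \eqref{bound} and polarization, the determinant is bounded independently of $a$. Hence $\|a\cdot\xi_{\h'}\|\le C\|a\cdot\xi_\h\|$ for a constant $C$, and the lemma follows.
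\end{proof}

\begin{lemma}\label{cartan}
A non-zero element $v\in\Lambda\g^*$ annihilated by a Cartan subalgebra $\fc$ of $\g$ is semistable.
\end{lemma}

\begin{proof}
Let $G$ be the simply connected complex group with Lie algebra $\g_\CC$. It acts on $\Lambda\g_\CC^*$. Let $\fb$ be a maximal solvable subalgebra containing $\fc_\CC$, and let $B\subset G$ be the corresponding connected subgroup. It is the preimage of a Borel subgroup of the quotient of $G$ by its radical. Hence $G=KB$ for some compact subset $K$.

Since $\fc_\CC$ is a Cartan subalgebra of $\fb$, we have $\fb=\fc_\CC+[\fb,\fb]$. Thus $Bv=B'v$, where $B'$ is the derived group of $B$. By Lie's theorem, $B'$ acts through a connected unipotent group. Orbits of such groups are closed, by the theorem of Kostant and Rosenlicht. So $Bv$ is bounded away from $0$, and so is $Gv=KBv$. The latter contains the $\Int(\g)$-orbit of $v$.
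\end{proof}

\subsection{Compact models}

Theorem \ref{models} follows from Proposition \ref{extension} and the next statement.

\begin{proposition}\label{closed}
The Killing algebra of a locally homogeneous unimodular structure on a closed manifold $M_0$ has semistable volume.
\end{proposition}

\begin{proof}
Here $Q$ is a principal $H$-bundle over all of $M_0$. We show that $\xi_\s$ has a non-zero class in the Lie algebra cohomology of $\g$.

The identity component of $H$ is $H^0=L_1\ltimes S$, where $L_1$ and $S=\exp(\fz)N$ are the connected subgroups with Lie algebras $\fl_1$ and $\s$. The group $S$ is contractible. The group $L_1$ is an almost direct product of a linear semisimple group and a compact torus. By Borel's theorem \cite{Bo}, it contains a cocompact discrete subgroup $\Gamma$. Since $H/H^0$ is finite, the manifold
$$M_1=Q/\Gamma S$$
is closed. Its dimension is $m=\dim\g/\s$. The fibre of $Q/\Gamma\to M_1$ is diffeomorphic to $S$, so this bundle has a smooth section $\sigma$.

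Through $\omega$, each $\beta\in\Lambda\g^*$ defines a differential form $\omega^*\beta$ on $Q$. By the Maurer--Cartan equation, $\omega^*$ is an injective map of complexes. The group $H^0$ acts with determinant $1$ on $\g/\h$ and on $\h/\s\simeq\fl_1$, so it fixes $\xi_\s$. Therefore $\omega^*\xi_\s$ is the pull-back of a volume form $\nu$ on $M_1$. In particular $d\xi_\s=0$.

Suppose that $\xi_\s=d\beta$ with $\beta\in\Lambda^{m-1}\g^*$. The action of $L_1$ on $\Lambda\g^*$ is completely reducible and commutes with $d$. After projecting onto the invariants, we may assume that $\beta$ is $L_1$-invariant. Then $\omega^*\beta$ descends to a form $\bar\beta$ on $Q/\Gamma$, and $\nu=d(\sigma^*\bar\beta)$. This contradicts Stokes' theorem on $M_1$.

Inner automorphisms act trivially on the cohomology of $\g$. Hence the orbit of $\xi_\s$ lies in the affine subspace $\xi_\s+d(\Lambda^{m-1}\g^*)$, which is closed and misses $0$. So $\xi_\s$ is semistable, and Lemma \ref{comparison} concludes the proof.
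\end{proof}

\section{Dynamics of invariant vector fields}

We return to a group $A$ of automorphisms of $\phi$ on a connected manifold $M$, and we fix a point $x$ with dense orbit. This point lies in every non-empty invariant open set, and in particular in the domain of every refinement.

Fix a refinement, and let $U$, $Q$, $H$ and $\g$ be the objects attached to it by Lemma \ref{singer}. The elements of $\g$ are also Killing fields of $\phi$, and the germ of $\phi$ at $x$ occurs at every point of $U$. By Proposition \ref{extension}, \emph{it suffices to prove that $\xi_\h$ is semistable}.

A vector of $\RR^n$ fixed by $H$ defines a vector field on $U$, namely the one having these constant components in the frames of $Q$. This vector field is $A$-invariant.

\begin{proposition}\label{alternative}
Suppose that a Cartan subalgebra of $\g$ normalizes $\n$. Then either $\xi_\h$ is semistable, or some $H$-fixed vector defines a vector field on $U$ of constant divergence $1$.
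\end{proposition}

\begin{proof}
Let $\q$ be the normalizer of $\n$ in $\g$. For $Y\in\q$, let $\delta(Y)$ be the trace of $\ad Y$ on $\g/\n$, so that $Y\cdot\xi_\n=-\delta(Y)\,\xi_\n$. If $\delta=0$, then $\xi_\n$ is annihilated by a Cartan subalgebra. In this case Lemmas \ref{cartan} and \ref{comparison} show that $\xi_\h$ is semistable.

Suppose that $\delta\neq0$. The reductive group $L$ preserves $\q$ and $\delta$. Taking an invariant complement to $\ker\delta$ in $\q$, we find an $L$-fixed element $Y\in\q$ with $\delta(Y)=-1$. We have $[Y,\fl]=0$ and $[Y,\n]\subset\n$. Hence the class of $Y$ in $\g/\h$ is fixed by $H=LN$. Moreover $\ad Y$ preserves $\h$ and acts by zero on $\h/\n$, so its trace on $\g/\h$ is $-1$.

The vector field $\widehat Y=\omega^{-1}(Y)$ on $Q$ projects to the vector field on $U$ defined by this fixed vector. The Maurer--Cartan equation gives $\mathcal L_{\widehat Y}\,\omega=-[Y,\omega]$, and therefore
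$$\mathcal L_{\widehat Y}(\omega^*\xi_\h)=\omega^*\xi_\h .$$
Locally, $\omega^*\xi_\h$ is a constant multiple of the pull-back of $\mu$. So the projected field has divergence $1$.
\end{proof}

The vector field obtained in this way need not be complete, and it need not extend to $M$. It is here that the dynamics is used.

\begin{lemma}\label{divergence}
Suppose that $\mu(M)<\infty$ and that the set $D$ of points with dense orbit has positive volume. Then no non-empty invariant open set $U$ carries an $A$-invariant vector field of divergence $1$.
\end{lemma}

\begin{proof}
Let $\varphi^t$ be the local flow of such a field. For $t>0$, let $U_t\subset U$ be the domain of $\varphi^t$. Both $U_t$ and $\varphi^t(U_t)$ are open and $A$-invariant. If they are non-empty, then both contain $D$. They therefore intersect, which means that $U_{2t}$ is non-empty.

Since $U_t\neq\emptyset$ for small $t$, we conclude that $D\subset U_t$ for all $t$. But $\varphi^t$ is injective and multiplies volume by $e^t$. Hence
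$$e^t\mu(D)\le e^t\mu(U_t)=\mu(\varphi^t(U_t))\le\mu(M)$$
for all $t>0$, which is impossible.
\end{proof}

Theorem \ref{main} follows: Lemma \ref{divergence} excludes the second case of Proposition \ref{alternative}, so $\xi_\h$ is semistable. It remains to verify the hypothesis on $\n$ in the two situations of the introduction.

\subsection{Reductive isotropy}

We prove Corollary \ref{reducible}. Ergodicity gives full volume to every non-empty invariant open set. Applying this to the saturations of a countable basis of the topology, we see that almost every orbit is dense.

Choose a refinement for which $\dim\h$ is minimal. The space $E\subset\RR^n$ of vectors annihilated by $\n$ is $H$-invariant, so it defines a smooth $A$-invariant subbundle of $TU$. By hypothesis, this subbundle has a smooth invariant complement over a dense invariant open set. The projection associated with this splitting is an invariant tensor field, and we add it to the refinement.

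The new isotropy algebra at $x$ is contained in $\h$. By minimality it equals $\h$. Thus $\n$ preserves a complement $E'$ of $E$ in $\RR^n$. If $E'$ were non-zero, Engel's theorem would give a non-zero vector of $E'$ annihilated by $\n$, contrary to the definition of $E$. Hence $E=\RR^n$, that is, $\n=0$. Theorem \ref{main} now applies. \qed

\subsection{Hyperbolic isotropy}

We prove Corollary \ref{hyperbolic}. Refine $\phi$ by the given vector fields $X_1,\dots,X_k$. Their components are constant on $Q$, and they are linearly independent at some point of $U$. These components therefore span a $k$-dimensional space $E_0\subset\RR^n$ fixed pointwise by $H$.

Let $\fa$ be a maximal abelian subspace of the space of symmetric elements of $\fl$. Let $E_1\supset E_0$ be the space of vectors annihilated by $\fa$.

\begin{lemma}\label{exponents}
We have $E_1=E_0$.
\end{lemma}

\begin{proof}
Let $f\in A$ be the element with exactly $k$ zero exponents. Choose a compact set $C\subset U$ of positive volume over which $Q$ has a continuous section. In this section, the derivative of the first return map of $f$ to $C$ is a cocycle with values in $H$.

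The derivatives of $f$ and $f^{-1}$ are bounded on $M$, and the return time is integrable by Kac's lemma. So this cocycle satisfies the integrability hypothesis of Oseledets' theorem. Its exponents are those of $f$ multiplied by the mean return time, which is almost everywhere positive and finite. Hence exactly $k$ of them vanish.

Filter $\RR^n$ by $H$-submodules so that $N$ acts trivially on the successive quotients. The Lyapunov exponents of a block triangular cocycle, counted with multiplicity, are those of its diagonal blocks. We may therefore replace the cocycle by its projection to $L$.

Every element of $L$ has the form $k_1\exp(Z)k_2$, with $k_1,k_2$ orthogonal and $Z\in\fa$. It thus has at least $\dim E_1$ singular values equal to $1$. The exponents are the growth rates of the singular values, so at least $\dim E_1$ of them vanish. This gives $\dim E_1\le k$.
\end{proof}

Let $\g_0$ be the centralizer of $\fa$ in $\g$. The algebra $\fa$ is abelian and acts diagonalizably on $\g$, so $\g_0$ contains a Cartan subalgebra of $\g$ \cite[Ch.~VII, \S2]{Bou}. The image of $\g_0$ in $\g/\h$ lies in $E_1=E_0$, which is annihilated by $\h$. Thus $\g_0$ normalizes $\h$. It then preserves the trace form of the action of $\h$ on $\g/\h$, and hence also the kernel $\n$ of that form. So Proposition \ref{alternative} applies.

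Every $H$-fixed vector lies in $E_1=E_0$. The vector field that it defines is therefore a linear combination of the $X_i$ with constant coefficients, and it extends smoothly to $M$. If its divergence were $1$ on $U$, it would be $1$ on the whole closed manifold $M$, contradicting the divergence theorem. Hence $\xi_\h$ is semistable, and $\phi$ is locally homogeneous. \qed

{\small
\noindent Short title: Extending the open-dense orbit.

\noindent Keywords: rigid geometric structures, local Killing fields, invariant volume, pseudo-Riemannian manifolds.

\noindent Mathematics Subject Classification: 53C24, 53C30, 53C50, 37C85.
}

\end{document}
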